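\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{mtheorem}{Main Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\OO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\mm}{\mathfrak m}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
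\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\ev}{ev}

\title[The function field of the Fargues--Fontaine curve]{The function field of the Fargues--Fontaine curve is $C_1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Fargues's conjecture that the function field of the Fargues--Fontaine curve, attached to a $p$-adic field and a complete algebraically closed field $F$ of characteristic $p$, is $C_1$. We encode approximate zeros of forms by polynomial conditions on Teichm\"uller digits, and obtain an exact zero after replacing $F$ by an ultrapower. We then prove a principle of Ax--Kochen--Ershov type: the function field over $F$ is existentially closed in the function field over any larger such field.
\end{abstract}

\maketitle

\section{Introduction}

This paper establishes the analogue of Tsen's theorem for the Fargues--Fontaine curve. We do so by reducing the solubility of equations over its function field to questions about the underlying valued field of characteristic $p$.

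We fix a finite extension $E$ of $\mathbb Q_p$ with uniformizer $\pi$ and residue field $\mathbb F_q$. The letters $F,F',F_0,\dots$ always denote algebraically closed extensions of $\mathbb F_q$ which are complete for a non-trivial non-archimedean absolute value. Embeddings between them are isometric. We write $X_F$ for the schematic Fargues--Fontaine curve of $E$ and $F$, and $K_F$ for its function field (see Section~\ref{sec:prelim}).

A field is $C_1$ if every form of degree $d\geq1$ in more than $d$ variables over it has a non-trivial zero. Function fields of curves over algebraically closed fields have this property, by Tsen's theorem. Although $X_F$ is not of finite type over any field, it behaves in many ways like such a curve, and Fargues conjectured in \cite{Far} that $K_F$ is $C_1$. We prove the following.

\begin{mtheorem}
For every $F$:
\begin{enumerate}
\item Forms $f_1,\dots,f_s$ of positive degree over $K_F$, in more than $\sum_i\deg f_i$ variables, have a common non-trivial zero in $K_F$. In particular, $K_F$ is $C_1$.
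\item For every extension $F\subseteq F'$, the field $K_F$ is existentially closed in $K_{F'}$.
\end{enumerate}
\end{mtheorem}

The two parts appear below as Theorems~\ref{thm:C1} and~\ref{thm:ec}. They imply that $K_F$ has cohomological dimension at most $1$ and that $X_F$ has \'etale cohomological dimension at most $2$, at all primes (Corollary~\ref{cor:cd}).

Earlier work in this direction has concerned cohomology. Fargues \cite{Far} proved that $\operatorname{Br}(X_F)=0$, and Bartling \cite{Bar} verified Fargues's conjectures on the \'etale cohomology of the curve for torsion prime to $p$. Cohomological dimension $1$ does not imply $C_1$, and we know of no field $F$ for which the $C_1$ property was previously established.

Tsen's count of unknowns and equations (see \cite{Lang}) does make sense on $X_F$, because the sections of $\OO(m)$ form a Banach--Colmez space of dimension $m$. Two things are missing. One is a principal ideal theorem, to turn the count into a solution. The other is a Nullstellensatz, to make that solution rational over $F$. The second is a real issue, since the Nullstellensatz can fail for perfectoid affinoid algebras \cite{Gle}.

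Our strategy has parallels with the work of Anscombe, Dittmann and Jahnke on finitely ramified fields \cite{ADJ}. They record approximate solubility in mixed characteristic as a condition on Teichm\"uller digits in characteristic $p$, show that good enough approximate solutions lift, and deduce transfer principles by passing to saturated extensions. Our proof has three analogous steps, with $F$ in place of the residue field and elements $\pi-[\varpi]$ in place of Eisenstein polynomials. Part (2) of the Main Theorem is the counterpart of their principle for existential closedness.

Several ingredients are borrowed. Lemma~\ref{lem:digits} is a form of the approximation lemma of Scholze \cite[Corollary~6.7]{Sch}, and we prove it by the division procedure of Kedlaya and Liu \cite[\S3.3]{KL}. Lemma~\ref{lem:newton} is Newton's method for exact complexes, as in \cite{Ham}. It plays the role of the Jacobian criterion of Fargues and Scholze \cite[\S IV.4]{FS}. The counting argument in Proposition~\ref{prop:algebraic} adapts the algebraicity criteria of Bogomolov--McQuillan \cite{BM} and Bost \cite{Bost}.

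\medskip
The paper is organized as follows. Section~\ref{sec:prelim} recalls the curve and compares it with ultrapowers. In Section~\ref{sec:digits} we find zeros of forms over an ultrapower of $F$. Section~\ref{sec:lifting} shows that unobstructed solutions descend to $F$. To handle arbitrary solutions, we attach to each of them an algebraic foliation in Section~\ref{sec:foliation}. In Section~\ref{sec:main} we show that this foliation has only one leaf, and deduce the Main Theorem.

\section{Preliminaries on the curve and its ultrapowers}\label{sec:prelim}

For a perfect $\mathbb F_q$-algebra $R$, let $W(R)$ be the ring of $\OO_E$-Witt vectors. Each element is uniquely a sum $z=\sum_{n\geq0}[z_n]\pi^n$, and we call the $z_n$ its \emph{digits}. For $\varpi\in F$ with $0<|\varpi|<1$, put $B^b(F)=W(\OO_F)[1/\pi,1/[\varpi]]$. This ring carries the Gauss norms $|z|_r=\sup_n|z_n|r^n$ for $0<r\leq1$. Let $B(F)$ be its completion for the norms with $r<1$, and set
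\[
P_m(F)=B(F)^{\varphi=\pi^m},\qquad P(F)=\bigoplus_{m\geq0}P_m(F),\qquad X_F=\operatorname{Proj}P(F).
\]
We put $|\pi|=q^{-1}$ and $\|\cdot\|=|\cdot|_{|\pi|}$. Tuples carry the maximum norm.

We use the following results of Fargues and Fontaine \cite{FF}; see also \cite[Chapter~II]{FS}.

\begin{fact}\label{fact}\leavevmode
\begin{enumerate}
\item $X_F$ is an integral regular noetherian $E$-scheme of dimension one, with algebraically closed residue fields at closed points. We have $H^0(\OO(m))=P_m(F)$ and $P_0(F)=E$. A non-zero element of $P_m(F)$ has exactly $m$ zeros, counted with multiplicity. Every closed point is the zero of an element of $P_1(F)$, unique up to $E^\times$.
\item Every vector bundle is a direct sum of stable bundles $\OO(\lambda)$ of slopes $\lambda\in\mathbb Q$, and slopes add in tensor products. We have $H^0(\OO(\lambda))\neq0$ exactly when $\lambda\geq0$, and then $H^1(\OO(\lambda))=0$. Pullback along $X_{F'}\to X_F$ preserves $\OO(\lambda)$.
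\item The norm $\|\cdot\|$ is multiplicative and makes $P_m(F)$ an $E$-Banach space. The map
\[
\ell\colon\mm_F\to P_1(F),\qquad \ell(a)=\sum_{k\in\mathbb Z}[a^{q^{-k}}]\pi^k,
\]
is a bijection.
\item For $0<|\varpi|<1$, the quotient of $B(F)$ by $\pi-[\varpi]$ is a valued field. The quotient map $\theta_\varpi$ satisfies $|\theta_\varpi([a])|=|a|$ and $|\theta_\varpi(z)|\leq|z|_{|\varpi|}$. It defines a closed point of $X_F$, at which $z\in P_m(F)$ vanishes if and only if $\theta_\varpi(z)=0$. The points given by $\varpi$ and $\varpi'$ differ unless $|\varpi'|=|\varpi|^{q^k}$ for some $k\in\mathbb Z$.
\end{enumerate}
\end{fact}

We call a bundle \emph{positive}, \emph{non-negative}, \emph{negative} or \emph{non-positive} if all its slopes are so. The global sections of a non-positive bundle have finite dimension over $E$.

\begin{lemma}\label{lem:generated}
A bundle $\cE$ is non-negative if and only if its global sections span its generic fibre.
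\end{lemma}
\begin{proof}
A summand of negative slope has no sections, which gives one direction. Conversely, let $\cE$ be non-negative and let $\cE'$ be the subbundle generically spanned by $H^0(\cE)$. Then $\cE'$ is non-negative, so $H^1(\cE')=0$ and hence $H^0(\cE/\cE')=0$. As $\cE/\cE'$ is non-negative, it vanishes.
\end{proof}

Fix $E$-linearly independent $t_1,t_2\in P_1(F)$. They have no common zero. For $m\geq1$, pullback along $(t_1:t_2)\colon X_F\to\mathbb P^1_E$ and a twist give an exact sequence $0\to\OO^{m-1}\to\OO(1)^m\to\OO(m)\to0$. So for every $F'\supseteq F$ the map
\begin{equation}\label{eq:coord}
P_1(F')^m\to P_m(F'),\qquad (u_j)\mapsto\sum_{j=1}^m u_j\,t_1^{j-1}t_2^{m-j},
\end{equation}
is surjective, and its kernel is a finite-dimensional $E$-space independent of $F'$. If $z$ is the image of $(\ell(a_j))_j$, we call the $a_j\in\mm_{F'}$ \emph{coordinates} of $z$. An element has at most $2^{\aleph_0}$ tuples of coordinates. Note that
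\begin{equation}\label{eq:norm}
\|\ell(a)\|=\max_k|a|^{q^{-k}}|\pi|^k
\end{equation}
is a strictly increasing function of $|a|$, unbounded as $|a|\to1$.

All ultrafilters $U$ are assumed countably incomplete. For a normed space $V$, the \emph{ultrapower} $V^U$ consists of the bounded families $(v_i)$, modulo those with $\lim_U\|v_i\|=0$. The field $F^U$ is again complete and algebraically closed.

\begin{lemma}\label{lem:ultra}
There are isometric isomorphisms $P_m(F^U)\cong P_m(F)^U$, compatible with products and with the inclusions of $P_m(F)$, under which $\ell((a_i))=(\ell(a_i))$. In particular, $\ell$ is continuous.
\end{lemma}
\begin{proof}
Let $I$ be the index set and $R=\OO_F^I$, so that $W(R)=W(\OO_F)^I$. The image of $R$ in $\OO_{F^U}$ contains $\varpi\OO_{F^U}$. Hence $W(R)[1/\pi,1/[\varpi]]$ maps onto $B^b(F^U)$.

If $(z_i)\in W(R)$ has image $z$, then $\|z\|=\lim_U\|z_i\|$, because digits of index at least $n$ contribute at most $|\pi|^n$. So $z\mapsto(z_i)$ extends to an isometric ring homomorphism from $B(F^U)$ to the ultrapower of the $\|\cdot\|$-completion of $B^b(F)$.

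The series $\ell(a)$ converges uniformly for $|a|\leq r<1$. Therefore $\ell((a_i))$ maps to $(\ell(a_i))$ whenever $\sup|a_i|<1$. By \eqref{eq:norm}, these are exactly the bounded families in $P_1(F)$. This settles $m=1$. The case $m\geq2$ follows from \eqref{eq:coord}, since bounded families lift along it by the open mapping theorem. For $m=0$, use that $E$ is locally compact.
\end{proof}

The subfield \emph{generated} over $F$ by some elements of $F'$ will mean the smallest complete algebraically closed subfield containing $F$ and these elements.

\begin{lemma}\label{lem:embed}
If $F'$ is generated over $F$ by a finite tuple $a$, then $F'$ embeds over $F$ into an ultrapower of $F$.
\end{lemma}
\begin{proof}
The $F$-points are dense in Berkovich affine space \cite[Proposition~2.1.15]{Ber}. So there are a bounded family of tuples $a_i$ in $F$ and an ultrafilter $U$ with $\lim_U|Q(a_i)|=|Q(a)|$ for all polynomials $Q$ over $F$. Multiplying the index set by $\mathbb N$, we can take $U$ countably incomplete. Then $a\mapsto(a_i)$ embeds $F(a)$ isometrically in $F^U$, and this embedding extends to $F'$.
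\end{proof}

\begin{lemma}\label{lem:move}
Let $F_0\subseteq F_1\subseteq F''$, where $F_1$ is generated over $F_0$ by an element $\alpha\notin F_0$. Let $c_i\to0$ in $F''$, and let $Z$ be a finite set of homogeneous elements of $P(F_1)$. For large $i$ there are $F_0$-embeddings $\beta_i\colon F_1\to F''$ with $\beta_i(\alpha)=\alpha+c_i$, such that $\beta_i(z)\to z$ for all $z\in Z$.
\end{lemma}
\begin{proof}
For large $i$ we have $|\alpha+c_i-a|=|\alpha-a|$ for all $a\in F_0$. As $F_0$ is algebraically closed, $\alpha\mapsto\alpha+c_i$ is then isometric on $F_0(\alpha)$, and it extends to the completion $M$. These embeddings converge pointwise to the inclusion of $M$. By continuity of roots, they extend to any given finite extension of $M$ in $F_1$ with the same property. Any further extension to $F_1$ is isometric.

Elements algebraic over $M$ are dense in $F_1$. A diagonal argument therefore makes $\beta_i$ converge to the identity on any given finite subset of $F_1$. Apply this to coordinates of the elements of $Z$, and use the continuity of $\ell$.
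\end{proof}

\section{Approximate zeros and their Teichm\"uller digits}\label{sec:digits}

The next lemma replaces one equation in characteristic zero, to any given precision, by one equation in characteristic $p$. It is essential that the number of equations does not grow with the precision.

\begin{lemma}\label{lem:digits}
Let $R=\OO_F[T_1^{1/p^\infty},\dots,T_M^{1/p^\infty}]$, and let $z\in W(R)$ satisfy $z(0)=0$. Let $\varpi\in F$ with $0<|\varpi|<1$, and let $k\geq0$. There is $Q\in R$ with $Q(0)=0$ such that
\[
\max\bigl(|\theta_\varpi(z(a))|,|\varpi|^k\bigr)=\max\bigl(|Q(a)|,|\varpi|^k\bigr)
\]
for all $F'\supseteq F$ and all $a\in\OO_{F'}^M$.
\end{lemma}
\begin{proof}
For a Witt vector $w=[w_0]+\pi w'$, put $w^+=[w_0]+[\varpi]w'$. This operation commutes with evaluation at $a$ and preserves $w$ modulo $\pi-[\varpi]$. Apply it $k$ times to $z$, and let $Q$ be the zeroth digit of the result. Then $Q(0)=0$.

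Call $w\in W(\OO_{F'})$ \emph{stable} if $|w_0|>|\varpi|\,|w'|_1$. In that case $|\theta_\varpi(w)|=|w_0|$. Moreover, $w^+$ is then stable too, since both $|w^+|_1$ and the absolute value of its zeroth digit equal $|w_0|$. If $w$ is not stable, then $|w^+|_1\leq|\varpi|\,|w|_1$.

So after $k$ steps, $z(a)$ has become either stable or of $|\cdot|_1$-norm at most $|\varpi|^k$. The equality holds in both cases.
\end{proof}

\begin{proposition}\label{prop:tsen}
Let $f_1,\dots,f_s$ be forms over $K_F$ of degrees $d_i\geq1$ in $n>\sum d_i$ variables. Then they have a common non-trivial zero in $K_{F^U}$, for any non-principal ultrafilter $U$ on $\mathbb N$.
\end{proposition}
\begin{proof}
Clearing denominators, we may assume that all coefficients lie in $P_h(F)$ for some $h$. Choose $m\geq1$ such that
\[
M:=nm>N:=\sum_i(d_im+h+1).
\]
For $F'\supseteq F$ and $a\in\mm_{F'}^M$, let $x(a)\in P_m(F')^n$ be the tuple with coordinates $a$. Under $\ell$, the $a$ with $x(a)=0$ form a finite-dimensional $E$-space independent of $F'$. A non-archimedean norm takes only countably many values on such a space. By \eqref{eq:norm}, we can therefore choose $r\in(0,1)$ such that $x(a)\neq0$ whenever $|a|=r$. Fix $r_1\in(r,1)$.

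The element $f_i(x(a))\in P_{d_im+h}(F')$ is zero as soon as it vanishes at $d_im+h+1$ distinct points. By Fact~\ref{fact}(4), we obtain $N$ functions $\Phi_1,\dots,\Phi_N$, each of the form $a\mapsto\theta_\varpi(f_i(x(a)))$ with $\varpi\in F$, whose vanishing is equivalent to that of all the $f_i(x(a))$.

We claim that for each $j$ and each $k\geq1$ there is $Q_{j,k}\in F[T^{1/p^\infty}]$ with $Q_{j,k}(0)=0$ and
\begin{equation}\label{eq:approx}
\max(|\Phi_j(a)|,1/k)=\max(|Q_{j,k}(a)|,1/k)\qquad\text{for all $F'$ and all $|a|\leq r_1$.}
\end{equation}
Indeed, truncate the series $\ell$, and approximate $t_1$, $t_2$ and the coefficients of $f_i$ by elements of $B^b(F)$. This approximates $f_i(x(a))$ to within $1/k$ in the norm $|\cdot|_{|\varpi|}$, uniformly for $|a|\leq r_1$, by $\pi^{-b}[\varpi]^{-b}z(a)$. Here $b\geq0$, and $z$ is as in Lemma~\ref{lem:digits}. Apply that lemma with sufficiently high precision and multiply the resulting $Q$ by $\varpi^{-2b}$.

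Fix $k$. After a power of Frobenius on the variables, $Q_{1,k},\dots,Q_{N,k}$ become ordinary polynomials. They vanish at $0$ and $N<M$, so their zero set contains an irreducible affine curve through $0$. The analytification of this curve is connected, and its $F$-points are dense \cite[Theorem~3.4.8, Proposition~2.1.15]{Ber}. The continuous function $\max_i|T_i|$ on it takes the value $0$ and is unbounded. Hence the $Q_{j,k}$ have common zeros in $F^M$ of norm arbitrarily close to $r$.

Choose such zeros $a_k$ with $|a_k|\leq r_1$ and $|a_k|\to r$, and let $a=(a_k)\in(F^U)^M$. For $k\geq l$, two applications of \eqref{eq:approx} give $|Q_{j,l}(a_k)|\leq1/l$. Thus $|Q_{j,l}(a)|\leq1/l$, and so $|\Phi_j(a)|\leq1/l$, for all $j$ and $l$. Therefore $x(a)$ is a common zero of the $f_i$. It is non-trivial because $|a|=r$.
\end{proof}

\section{Lifting lemmas}\label{sec:lifting}

We now give conditions under which solutions over an ultrapower come from exact solutions. A \emph{polynomial map} of Banach spaces is a finite sum of maps $x\mapsto A(x,\dots,x)$ with $A$ bounded and multilinear. A family of polynomial maps is \emph{bounded} if the degrees and the norms of the $A$ are bounded. Such a family induces a polynomial map of ultrapowers. We write $DG(x)$ for the derivative of $G$ at $x$.

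\begin{lemma}\label{lem:newton}
Let $V,W,W'$ be $E$-Banach spaces. Let $G_i\colon V\to W$ and $S_i\colon V\to\Hom(W,W')$ be bounded families of polynomial maps with $S_i(y)G_i(y)=0$ for all $y$. Write $G,S$ for the induced maps on ultrapowers. Suppose that $x\in V^U$ satisfies $G(x)=0$ and
\[
\ker S(x)\subseteq\operatorname{im}DG(x)\qquad\text{in }W^U.
\]
Then $x$ has a representative $(x_i)$ with $G_i(x_i)=0$ for almost all $i$.
\end{lemma}
\begin{proof}
Start with any representative $(x_i)$. We claim that there is $\kappa\geq1$ such that, for almost all $i$, every $w\in W$ admits $v\in V$ with
\begin{equation}\label{eq:newton}
\|v\|\leq\kappa\|w\|,\qquad \|w-DG_i(x_i)v\|\leq\max\bigl(\kappa\|S_i(x_i)w\|,\,|\pi|\,\|w\|\bigr).
\end{equation}
If not, countable incompleteness gives constants $\kappa_i$ with $\lim_U\kappa_i=\infty$, and vectors $w_i$ with $|\pi|<\|w_i\|\leq1$, for which \eqref{eq:newton} has no solution. Since $v=0$ is not a solution, $\|S_i(x_i)w_i\|<1/\kappa_i$. So $(w_i)$ lies in $\ker S(x)$, and it equals $DG(x)(v_i)$ for some bounded family $(v_i)$. These $v_i$ solve \eqref{eq:newton} for almost all $i$, a contradiction.

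Let $\varepsilon_i=\|G_i(x_i)\|$, so that $\lim_U\varepsilon_i=0$. Suppose that $\|y-x_i\|\leq\kappa\varepsilon_i$ and that $w=G_i(y)$ has norm at most $\varepsilon_i$. Choose $v$ as in \eqref{eq:newton}. Then
\[
S_i(x_i)w=(S_i(x_i)-S_i(y))w\qquad\text{and}\qquad G_i(y-v)-(w-DG_i(x_i)v)
\]
both have norm $O(\varepsilon_i\|w\|)$, with constants independent of $i$ and $y$. Hence $\|G_i(y-v)\|\leq|\pi|\,\|w\|$ for almost all $i$. Iterating from $y=x_i$, we converge to a zero of $G_i$ within $\kappa\varepsilon_i$ of $x_i$.
\end{proof}

Let $\cZ$ be affine and of finite type over $X_F$. A \emph{section over $F'$} is an $X_F$-morphism $x\colon X_{F'}\to\cZ$. If it lands in the smooth locus of $\cZ\to X_F$, we put $\cT_x=x^*T_{\cZ/X_F}$. We call $x$ \emph{free} if moreover $\cT_x$ is non-negative.

As $\OO(1)$ is ample, $\cZ$ is a closed subscheme of the total space of a bundle $\cE=\bigoplus\OO(m_i)$ with $m_i\geq0$. Its ideal sheaf is generated by a finite tuple $G$ of homogeneous polynomials in $P(F)[T]$, where $\deg T_i=m_i$. The relations among these generators are generated by the rows of a homogeneous matrix $S$. Sections over $F'$ are the zeros of $G$ in $V(F')=\bigoplus P_{m_i}(F')$.

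For a section $x$ in the smooth locus, $S(x)$ is dual to a presentation of the conormal bundle along $x$. So there is an exact sequence
\[
0\longrightarrow\cT_x\longrightarrow\cE\xrightarrow{DG(x)}\cF\xrightarrow{S(x)}\cF',
\]
where $\cF$ and $\cF'$ are sums of line bundles. If $x$ is free, then $H^1(\cT_x)=0$, so that
\begin{equation}\label{eq:exact}
H^0(\cE)\xrightarrow{DG(x)}H^0(\cF)\xrightarrow{S(x)}H^0(\cF')\qquad\text{is exact.}
\end{equation}
By Lemma~\ref{lem:ultra}, this is the hypothesis of Lemma~\ref{lem:newton} when $F'$ is an ultrapower.

\begin{proposition}\label{prop:descent}
Let $x$ be a free section of $\cZ$ over $F'$. Let $\cZ^\circ,\cZ^{\circ\circ}\subseteq\cZ$ be open subsets, such that $x$ lands in $\cZ^\circ$ and sends the generic point into $\cZ^{\circ\circ}$. Then some section over $F$ has the same two properties.
\end{proposition}
\begin{proof}
The hypotheses are insensitive to changing the field over which $x$ is viewed. We may thus replace $F'$ by the subfield generated by coordinates of $x$, and then assume $F'=F^U$ by Lemma~\ref{lem:embed}. By \eqref{eq:exact} and Lemma~\ref{lem:newton}, we have $x=(x_i)$ with almost all $x_i$ sections over $F$.

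A homogeneous polynomial which is non-zero at $x$ is non-zero at almost all $x_i$. This gives the condition on $\cZ^{\circ\circ}$.

Let the homogeneous polynomials $H_l$ cut out $\cZ\setminus\cZ^\circ$. The $H_l(x)$ have no common zero. For large $\nu$, the map $(b_l)\mapsto\sum b_lH_l(x)$ is therefore onto $P_\nu(F^U)$, because the kernel of the corresponding surjection of bundles becomes non-negative. Apply Lemma~\ref{lem:newton}, with $S_i=0$, to the maps $(b_l)\mapsto\sum b_lH_l(x_i)-t_1^\nu$, and likewise with $t_2$. For almost all $i$, both $t_1^\nu$ and $t_2^\nu$ lie in the ideal generated by the $H_l(x_i)$. Hence $x_i$ lands in $\cZ^\circ$.
\end{proof}

We shall also need to preserve an upper bound on slopes.

\begin{definition}
Let $j\colon\cV\to\cZ$ be a morphism of schemes that are affine and of finite type over $X_F$. A section $v$ of $\cV$ is \emph{good} if $v$ is free, $x=j\circ v$ lands in the smooth locus of $\cZ$, and $\cT_v\to\cT_x$ is injective with locally free, non-positive cokernel.
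\end{definition}

\begin{corollary}\label{cor:good}
Suppose that $\cV$ has a good section over $F'$ sending the generic point into an open subset $\cV^{\circ\circ}$. Then it has such a section over $F$.
\end{corollary}
\begin{proof}
Let $v$ be the given section. It lands in the open set $\cV^\circ$ where $\cV$ is smooth, $j$ is unramified, and $\cZ$ is smooth at the image. Let $\cN$ be a coherent sheaf on $\cV$ extending the normal bundle of $j$ on $\cV^\circ$. For $a\geq1$, consider
\[
\mathcal W=\Spec_\cV\Sym\bigl(\Omega_{\cV/X_F}^{\oplus a}\oplus\cN^{\oplus a}\bigr).
\]
Over $\cV^\circ$, this parametrizes $a$ tangent vectors together with $a$ conormal vectors.

The bundles $\cT_v$ and $v^*\cN^\vee$ are non-negative. By Lemma~\ref{lem:generated}, for large $a$ we can lift $v$ to a section of $\mathcal W$ whose vectors generically span both. This lift is free, since its tangent bundle is an extension of non-negative bundles.

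Spanning is an open condition on $\mathcal W$. Proposition~\ref{prop:descent} thus gives a section of $\mathcal W$ over $F$ which lies above $\cV^\circ$, lies generically above $\cV^{\circ\circ}$, and generically spans. Its image in $\cV$ is good, again by Lemma~\ref{lem:generated}.
\end{proof}

\section{The foliation attached to a section}\label{sec:foliation}

In this section we fix $F\subseteq F'$ and abbreviate $X=X_F$, $X'=X_{F'}$, $K=K_F$ and $K'=K_{F'}$. Note that $X$ is excellent, being a Dedekind scheme of characteristic zero.

A \emph{model} is an integral, smooth, quasi-projective $X$-scheme $\cY$ together with a dominant $X$-morphism $\sigma\colon X'\to\cY$. We use $\sigma$ to view the function field of $\cY$ as a subfield of $K'$.

\begin{lemma}\label{lem:model}
Let $\cY$ be an integral quasi-projective $X$-scheme and $\sigma\colon X'\to\cY$ a dominant $X$-morphism. Then $\sigma$ factors through a model which maps birationally to $\cY$. In particular, every finitely generated extension of $K$ inside $K'$ is the function field of a model.
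\end{lemma}
\begin{proof}
By \cite[Theorem~1.1]{Tem}, there is a projective birational morphism $\cY'\to\cY$ with $\cY'$ regular. The section lifts to $\cY'$ by properness. It suffices to show that the lift $\sigma'$ lands in the smooth locus of $\cY'\to X$.

Let $y\in X'$. If $y$ lies over the generic point of $X$, then $\sigma'(y)$ lies on the generic fibre, which is regular. Otherwise, a uniformizer of $X$ at the image of $y$ remains a uniformizer at $y$, by Fact~\ref{fact}(1). It is therefore not in the square of the maximal ideal at $\sigma'(y)$, and the fibre is again regular there. Since $\cY'\to X$ is flat and we are in characteristic zero, it is smooth at $\sigma'(y)$.

For the last statement, choose a projective $K$-variety with the given function field and take its closure in some $\mathbb P^N_X$.
\end{proof}

Starting from any model $(\cY_0,\sigma_0)$, we construct a tower of models $(\cY_j,\sigma_j)$ with function fields $L_j$. Put $\cT_j=\sigma_j^*T_{\cY_j/X}$, and let $\cG_j\subseteq\cT_j$ be the sum of the summands of positive slope. This is a step of the Harder--Narasimhan filtration, so it is canonical. It defines a lift of $\sigma_j$ to a Grassmann bundle of $T_{\cY_j/X}$. We obtain $(\cY_{j+1},\sigma_{j+1})$ by applying Lemma~\ref{lem:model} to the closure of the image of this lift.

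\begin{lemma}\label{lem:tower}
The differential $\cT_{j+1}\to\cT_j$ maps $\cG_{j+1}$ into $\cG_j$. For large $j$, the map $\cG_{j+1}\to\cG_j$ is an isomorphism.
\end{lemma}
\begin{proof}
The first statement holds because $\cT_j/\cG_j$ is non-positive. The map from $\cY_{j+1}$ to the Grassmann bundle is generically an immersion. Hence the kernel of $\cT_{j+1}\to\cT_j$ embeds in the relative tangent bundle $\cG_j^\vee\otimes\cT_j/\cG_j$, which is negative.

The kernel of $\cG_{j+1}\to\cG_j$ thus has negative degree unless it is zero. The cokernel is a quotient of a positive bundle, so it has positive degree unless it is zero. Therefore $\deg\cG_{j+1}\leq\deg\cG_j$, with equality only for an isomorphism. These degrees are non-negative integers, so they stabilize.
\end{proof}

Discarding finitely many terms, we identify all $\cG_j$ with one positive bundle $\cG$, of rank $g\geq0$. Let $L=\bigcup_jL_j\subseteq K'$. The generic fibre of $\cT_j$ is $\operatorname{Der}_K(L_j,K')$, so the generic fibre of $\cG$ is a space of $K$-derivations $L\to K'$.

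For a closed point $y\in X'$, put
\[
A_y=\bigcup_j\OO_{\cY_j,\sigma_j(y)}\subseteq\OO_{X',y}.
\]
Choose $z_1,\dots,z_g\in\OO_{\cY_0,\sigma_0(y)}$ whose differentials give a basis of the stalk $\cG_y^\vee$. We call the dual basis $\partial_1,\dots,\partial_g$ of $\cG_y$ a \emph{frame at $y$}. Thus $\partial_i(z_k)=\delta_{ik}$.

\begin{lemma}\label{lem:frame}
The derivations of a frame at $y$ preserve $A_y$ and commute. The field $L_{j+1}$ is generated over $L_j$ by the sets $\partial_i(L_j)$. The $L$-span $\mathcal D$ of a frame is independent of all choices.
\end{lemma}
\begin{proof}
Consider the open subset of the Grassmann bundle over $\cY_j$ on which $dz_1,\dots,dz_g$ trivialize the dual of the tautological bundle. It contains the image of $\sigma_{j+1}(y)$. Applying the dual basis to local functions on $\cY_j$ gives regular functions on this subset, and these include its standard affine coordinates. Hence $\partial_i$ maps $\OO_{\cY_j,\sigma_j(y)}$ into $\OO_{\cY_{j+1},\sigma_{j+1}(y)}$, and $L_{j+1}$ is as described. For another frame we have $\partial'_i=\sum_k\partial'_i(z_k)\partial_k$ with coefficients in $L$, so $\mathcal D$ is well defined.

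Take the bracket of two elements of $\mathcal D$, restrict it to $L_j$, and reduce it modulo $\cG_j$. This operation is $L$-bilinear and alternating. It defines a rational homomorphism $\bigwedge^2\cG\to\cT_j/\cG_j$, which is regular at each $y$ because frames at $y$ preserve $A_y$. The source is positive and the target is non-positive, so the homomorphism is zero. Thus $[\partial_i,\partial_k]$ restricts on each $L_j$ to an element of the generic fibre of $\cG_j$. It kills $z_1,\dots,z_g$, so it vanishes.
\end{proof}

Let $C\subseteq L$ be the field of constants of $\mathcal D$. It contains $K$.

\begin{proposition}\label{prop:algebraic}
The field $L$ is finitely generated over $K$ and has transcendence degree $g$ over $C$.
\end{proposition}
\begin{proof}
If $g=0$, then $L=L_0=C$. Assume $g\geq1$, and let $\mu>0$ be the least slope of $\cG$. Embed $\cY_0$ in $\mathbb P^N_X$. Then $\sigma_0$ is given by $x_0,\dots,x_N\in P_m(F')$ without common zero, for some $m\geq0$. We may assume $x_0\neq0$. We shall bound the dimension of the $C$-span of the monomials of degree $d$ in $x_0/x_0,\dots,x_N/x_0$.

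Let $\mathcal D$ act on the first factor of $L\otimes_KK'$, and let $\ev\colon L\otimes_KK'\to K'$ be multiplication. Say that $\phi\in L\otimes_KK'$ has \emph{order at least $k$} if $\ev(\partial^I\phi)=0$ for all multi-indices with $|I|<k$. In that case
\[
(\delta_1,\dots,\delta_k)\mapsto\ev(\delta_1\cdots\delta_k\phi)
\]
is a symmetric $L$-multilinear form on $\mathcal D$, the \emph{leading form} of $\phi$. These notions do not depend on the frame. Multiplying $\phi$ by $u\in L^\times$ preserves its order and multiplies its leading form by $u$.

Let $\cE$ be the trivial bundle on $X'$ of forms of degree $d$ in $N+1$ variables. To a rational section $H=\sum c_\alpha T^\alpha$ and an index $a$ with $x_a\neq0$, attach $\phi_H=\sum(x^\alpha/x_a^d)\otimes c_\alpha$. Let $\cE^k\subseteq\cE$ be the subbundle of those $H$ for which $\phi_H$ has order at least $k$. The leading form of $\phi_H$, multiplied by $x_a^d$, is independent of $a$. It gives an injection
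\[
\cE^k/\cE^{k+1}\hookrightarrow\Sym^k\cG^\vee\otimes\OO(md).
\]
To see that this map is regular at $y$, use a frame at $y$ and an index $a$ with $x_a(y)\neq0$.

Write $r_k$ for the rank of $\cE^k/\cE^{k+1}$, and put $r=\sum r_k$. The bundle $\cE/\bigcap_k\cE^k$ is a quotient of a trivial bundle, so
\[
0\leq\sum_k\deg(\cE^k/\cE^{k+1})\leq\sum_kr_k(md-k\mu).
\]
Hence the terms with $k\leq2md/\mu$ make up at least half of $r$. Since $r_k\leq\binom{k+g-1}{g-1}$, we obtain $r=O(d^g)$.

The number $r$ is the rank of the matrix $(\partial^I(x^\alpha/x_0^d))_{I,\alpha}$, whose entries lie in $L$. The kernel of this matrix over $L$ is stable under the $\partial_i$, so its reduced echelon basis has entries in $C$. Therefore $r$ is the dimension of the $C$-span of the monomials $x^\alpha/x_0^d$. It follows that the compositum $CL_0$ has transcendence degree at most $g$ over $C$.

The $z_i$ are algebraically independent over $C$, so $L_0$ is algebraic over $C(z)$. Choose a subfield $C_0\subseteq C$, finitely generated over $K$, such that $C_0L_0$ is algebraic over $C_0(z)$. Differentiating minimal polynomials shows that $C_0L_0$ is stable under the $\partial_i$. By Lemma~\ref{lem:frame}, it contains every $L_j$. Thus $L=C_0L_0$, and both assertions follow.
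\end{proof}

Now fix $j$ with $L_j=L$, and write $(\cY,\sigma)=(\cY_j,\sigma_j)$. Embed $\cY$ in some $\mathbb P^N_X$, and represent $\sigma$ by a tuple $x\in P_m(F')^{N+1}$ without common zero. Let $\cZ$ be the cone over the closure of $\cY$, taken inside the total space of $\OO(m)^{N+1}$. Then $x$ is a section of $\cZ$. It lands in an open subset which is a $\mathbb G_m$-torsor over $\cY$, so we have an exact sequence
\begin{equation}\label{eq:euler}
0\to\OO\to\cT_x\to\cT_j\to0.
\end{equation}
Choose generators $\gamma_1,\dots,\gamma_b$ of $C$ over $K$. Write $\gamma_i=H_i(x)/H_0(x)$, where $H_0,\dots,H_b$ are forms of one common degree with coefficients in a single $P_h(F)$, and $H_0(x)\neq0$.

\begin{lemma}\label{lem:leaf}
Let $F\subseteq F_1\subseteq F'$ with $C\subseteq K_{F_1}$, and put $X_1=X_{F_1}$. There is an integral scheme $\cV$, finite over $\cZ\times_XX_1$, on which $H_i=\gamma_iH_0$ for all $i$, and such that $x$ lifts to a good section of $\cV$ over $F'$.
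\end{lemma}
\begin{proof}
The functions $H_i/H_0$ define a dominant rational map from $\cY_K$ to a variety with function field $C$. It is generically smooth of relative dimension $g$. Its fibre over the $K_{F_1}$-point $\gamma$ is therefore smooth of dimension $g$ at $\sigma$. Let $\Lambda$ be the component of this fibre through $\sigma$, and let $\cV_0$ be the normalization of its closure in $\cY\times_XX_1$. By properness, $\sigma$ lifts uniquely to $\lambda\colon X'\to\cV_0$. We claim that $\cV_0$ is smooth over $X_1$ along $\lambda$, and that $\lambda^*T_{\cV_0/X_1}$ maps isomorphically onto $\cG$.

Let $y\in X'$ be closed and $R=\OO_{X',y}$. The morphism $\Spec R\to X_1$ is flat with regular fibres in characteristic zero. So the base change $\cV_{0,R}$ is normal, and it is the normalization of the closure of $\Lambda_{K'}$ in $\cY_R$. By Lemma~\ref{lem:frame}, a frame at $y$ gives a ring homomorphism
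\[
A_y\to R[[s_1,\dots,s_g]],\qquad a\mapsto\sum_I\partial^I(a)s^I/I!.
\]
This defines a morphism $\Spec R[[s]]\to\cY_R$ which restricts to $\sigma$ at $s=0$.

The homomorphism sends $z_i$ to $z_i+s_i$, and its extension $L\to K'[[s]]$ fixes $C$. Thus over $K'$ our morphism gives the formal completion of $\Lambda_{K'}$ at $\sigma$. In particular, it dominates a component of the closure of $\Lambda_{K'}$, and so it lifts to $\cV_{0,R}$. The induced map from the completed local ring of $\cV_{0,R}$ at $\lambda(y)$ to $\widehat R[[s]]$ is surjective, as its image contains $\widehat R$ and the $s_i$. By excellence, its source is a normal domain of dimension $g+1$. Hence it is an isomorphism. The tangent vector $\partial/\partial s_i$ maps to $\partial_i$, which proves the claim.

Let $\cV$ be the normalization of the closure of the cone over $\Lambda$ in $\cZ\times_XX_1$. Above the $\mathbb G_m$-torsor, it is the pullback of $\cV_0$. So $x$ lifts to a section $v$ in the smooth locus of $\cV$, and $\cT_v$ is the preimage of $\cG$ in \eqref{eq:euler}. This bundle is non-negative, and $\cT_x/\cT_v\cong\cT_j/\cG$ is non-positive.
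\end{proof}

\section{Existential closedness and the $C_1$ property}\label{sec:main}

\subsection{Rigidity of the leaves}

We keep the notation of Section~\ref{sec:foliation}. The idea of the next proof is that a leaf not defined over $K$ has very many conjugates nearby, whereas a non-positive normal bundle leaves room for only $2^{\aleph_0}$ of them.

\begin{proposition}\label{prop:constants}
We have $C=K$.
\end{proposition}
\begin{proof}
Suppose not. Write $\gamma_i=a_i/a_0$, with $a_0,\dots,a_b\in P_e(F')$ having no common zero; necessarily $e\geq1$. Choose coordinates for the $a_i$, and let $F_1$ be the field they generate over $F$. Then $F_1\neq F$. Passing to a minimal generating subset, we find one of these coordinates, $\alpha$, and a field $F_0\supseteq F$ not containing $\alpha$, such that $\alpha$ generates $F_1$ over $F_0$.

Take $\cV$ from Lemma~\ref{lem:leaf}. By Corollary~\ref{cor:good}, applied with base field $F_1$, it has a good section $\tilde v$ over $F_1$ whose image $\tilde x$ in $\cZ$ satisfies $H_0(\tilde x)\neq0$.

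Let $G$ be equations for $\cZ$ over $P(F)$. Embed $\cV$ in the total space of $\OO(m)^{N+1}\oplus\cE'$, where $\cE'$ is a sum of line bundles, so that the map to $\cZ$ is the first projection. Choose equations $G'$ for $\cV$ over $P(F_1)$ which include $G$ and the polynomials $a_0H_i-a_iH_0$. Let $S'$ be a matrix of relations for $G'$, as in Section~\ref{sec:lifting}.

Fix $F''\supseteq F_1$ of cardinality greater than $2^{\aleph_0}$, and put $V=P_m(F'')^{N+1}$. Let $T\subseteq V$ be the space of sections over $F''$ of the subbundle $\cT_{\tilde v}\subseteq\OO(m)^{N+1}$. The quotient bundle embeds in a sum of line bundles, so $T$ is the kernel of a matrix over $P(F'')$ and hence closed. Closed subspaces of $E$-Banach spaces are complemented \cite[\S10]{Schn}, so we may fix a continuous projection $\pr\colon V\to T$.

The first projection is a continuous bijection $\ker DG'(\tilde v)\to T$, and so has bounded inverse. Let $U$ be a non-principal ultrafilter on $\mathbb N$. By \eqref{eq:exact} and Lemma~\ref{lem:newton}, applied to the linear map $DG'(\tilde v)$, the kernel of this map commutes with ultrapowers. Hence
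\begin{equation}\label{eq:T}
T^U\text{ is the space of sections of }\cT_{\tilde v}\text{ over }(F'')^U.
\end{equation}
For $\varepsilon>0$, consider the slice
\[
\Sigma_\varepsilon=\{y\in V: G(y)=0,\ \pr(y-\tilde x)=0,\ \|y-\tilde x\|<\varepsilon\}.
\]

\smallskip
\emph{Claim 1. For small $\varepsilon$, the set $\Sigma_\varepsilon$ has at most $2^{\aleph_0}$ elements.}

Suppose that $\Sigma_{1/k}$ is larger for every $k$. Partition it into closed balls of radius $|\pi|^n$, for each $n\geq0$. If each ball split into finitely many balls at the next level, the set would have at most $2^{\aleph_0}$ elements. So there are $n_k$ and points $y_{k,0},y_{k,1},\dots\in\Sigma_{1/k}$ whose mutual distances lie in $(|\pi|^{n_k+1},|\pi|^{n_k}]$. The vectors
\[
w_l=\bigl(\pi^{-n_k}(y_{k,l}-y_{k,0})\bigr)_k\in V^U\qquad(l\geq0)
\]
have norm at most $1$ and mutual distances at least $|\pi|$. They are killed by $\pr$. They are also killed by $DG(\tilde x)$, since
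\[
0=G(y_{k,l})-G(y_{k,0})=DG(\tilde x)(y_{k,l}-y_{k,0})+O(|\pi|^{n_k}/k).
\]
By \eqref{eq:T}, the common kernel of $\pr$ and $DG(\tilde x)$ in $V^U$ injects into the space of sections of $\cT_{\tilde x}/\cT_{\tilde v}$ over $(F'')^U$. This bundle is non-positive, so the kernel has finite dimension over $E$. Its unit ball is compact, which contradicts the existence of the $w_l$.

\smallskip
\emph{Claim 2. Let $\varepsilon>0$. For every sufficiently small $c\in F''$ there are an $F_0$-embedding $\beta\colon F_1\to F''$ with $\beta(\alpha)=\alpha+c$ and a point $y\in\Sigma_\varepsilon$ with $\beta(a_0)H_i(y)=\beta(a_i)H_0(y)$ for all $i$.}

Suppose that this fails for a sequence $c_k\to0$. By Lemma~\ref{lem:move}, there are embeddings $\beta_k$ with $\beta_k(\alpha)=\alpha+c_k$ such that $\beta_k(G')\to G'$ and $\beta_k(S')\to S'$ coefficientwise. We apply Lemma~\ref{lem:newton} at the point $\tilde v$ to the maps
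\[
(y,y')\mapsto\bigl(\beta_k(G')(y,y'),\ \pr(y-\tilde x)\bigr),
\]
with relations given by $\beta_k(S')$ on the first component.

To check the hypothesis, let $(w,\tau)$ satisfy $S'(\tilde v)w=0$ and $\tau\in T^U$. By \eqref{eq:exact}, $w$ has a preimage under $DG'(\tilde v)$. By \eqref{eq:T}, we can adjust this preimage by an element of $\ker DG'(\tilde v)$ so that its first component projects to $\tau$.

We thus obtain exact zeros $(y_k,y'_k)$ for almost all $k$, with $\lim_U\|y_k-\tilde x\|=0$. As $\beta_k$ fixes $G$ and the $H_i$, almost all $y_k$ have the required properties. This contradiction proves the claim.

\smallskip
Choose $\varepsilon$ as in Claim~1, and so small that $H_0$ has no zero on $\Sigma_\varepsilon$. For each small $c$, choose $\beta_c$ and $y_c$ by Claim~2. Then $\beta_c(\gamma_i)=H_i(y_c)/H_0(y_c)$, so the tuple $\beta_c(\gamma)$ takes at most $2^{\aleph_0}$ values.

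This tuple determines $(\beta_c(a_i))_i$ up to a factor in $E^\times$, because these sections have no common zero. In turn, each $\beta_c(a_i)$ has at most $2^{\aleph_0}$ tuples of coordinates, and $\alpha+c$ occurs in one of them for some $i$. So there are at most $2^{\aleph_0}$ small elements $c\in F''$. This contradicts the choice of $F''$.
\end{proof}

\subsection{Proof of the Main Theorem}

\begin{theorem}[Existential closedness]\label{thm:ec}
For every extension $F\subseteq F'$, the field $K_F$ is existentially closed in $K_{F'}$.
\end{theorem}
\begin{proof}
It suffices to show that every finitely generated $K$-subalgebra $A\subseteq K'$ admits a $K$-homomorphism to $K$. Apply Section~\ref{sec:foliation} to a model of the fraction field of $A$. We obtain a model $(\cY,\sigma)$ whose function field $L$ contains $A$. Hence a dense open subset of $\cY_K$ maps to $\Spec A$.

By Propositions~\ref{prop:algebraic} and~\ref{prop:constants}, $L$ has transcendence degree $g$ over $K$. The subbundle $\cG$ of $\sigma^*T_{\cY/X}$ therefore has full rank, so $\sigma^*T_{\cY/X}$ is positive. By \eqref{eq:euler}, the section $x$ of the cone $\cZ$ is free. Proposition~\ref{prop:descent} now gives a $K$-point in every dense open subset of $\cY_K$, and hence a $K$-point of $\Spec A$.
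\end{proof}

\begin{theorem}[Fargues's conjecture]\label{thm:C1}
Forms $f_1,\dots,f_s$ of positive degree over $K_F$, in more than $\sum_i\deg f_i$ variables, have a common non-trivial zero in $K_F$.
\end{theorem}
\begin{proof}
They have one in $K_{F^U}$ by Proposition~\ref{prop:tsen}. Apply Theorem~\ref{thm:ec} with $F'=F^U$.
\end{proof}

\begin{corollary}\label{cor:cd}
The field $K_F$ has cohomological dimension at most $1$. For every torsion \'etale sheaf $\cF$ on $X_F$, we have $H^i(X_F,\cF)=0$ for $i\geq3$.
\end{corollary}
\begin{proof}
The first statement holds for every $C_1$ field \cite[II.3]{Ser}. Let $\eta\colon\Spec K_F\to X_F$ be the generic point. The strictly henselian local rings at closed points have residue characteristic zero, so their fraction fields have Galois group $\widehat{\mathbb Z}$. Hence $R^i\eta_*\eta^*\cF=0$ for $i\geq2$.

The sheaf $R^1\eta_*\eta^*\cF$, and the kernel and cokernel of $\cF\to\eta_*\eta^*\cF$, have zero generic stalk. As the closed points have algebraically closed residue fields, these sheaves have no higher cohomology. The Leray spectral sequence for $\eta$ gives the result.
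\end{proof}

\begin{remark}
Section~\ref{sec:foliation} uses characteristic zero, both for resolution of singularities and for Taylor expansions along the foliation. We make no claim about the analogous curve for a local field $E$ of positive characteristic.
\end{remark}

\begin{thebibliography}{99}
\bibitem{ADJ} S.~Anscombe, P.~Dittmann and F.~Jahnke, \emph{Ax--Kochen--Ershov principles for finitely ramified henselian fields}, Trans. Amer. Math. Soc. 377 (2024); arXiv:2305.12145.
\bibitem{Bar} S.~Bartling, \emph{Sur la cohomologie \'etale de la courbe de Fargues--Fontaine}, preprint, 2022.
\bibitem{Ber} V.~Berkovich, \emph{Spectral theory and analytic geometry over non-Archimedean fields}, Math. Surveys Monogr. 33, Amer. Math. Soc., 1990.
\bibitem{BM} F.~Bogomolov and M.~McQuillan, \emph{Rational curves on foliated varieties}, in: Foliation theory in algebraic geometry, Springer, 2016, 21--51.
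\bibitem{Bost} J.-B.~Bost, \emph{Algebraic leaves of algebraic foliations over number fields}, Publ. Math. IH\'ES 93 (2001), 161--221.
\bibitem{Far} L.~Fargues, \emph{$G$-torseurs en th\'eorie de Hodge $p$-adique}, Compos. Math. 156 (2020), 2076--2110.
\bibitem{FF} L.~Fargues and J.-M.~Fontaine, \emph{Courbes et fibr\'es vectoriels en th\'eorie de Hodge $p$-adique}, Ast\'erisque 406 (2018).
\bibitem{FS} L.~Fargues and P.~Scholze, \emph{Geometrization of the local Langlands correspondence}, arXiv:2102.13459.
\bibitem{Gle} I.~Gleason, \emph{Perfectoid Nullstellensatz: results and counterexamples}, preprint, 2024.
\bibitem{Ham} R.~Hamilton, \emph{Deformation of complex structures on manifolds with boundary. I}, J. Differential Geom. 12 (1977), 1--45.
\bibitem{KL} K.~Kedlaya and R.~Liu, \emph{Relative $p$-adic Hodge theory: foundations}, Ast\'erisque 371 (2015).
\bibitem{Lang} S.~Lang, \emph{On quasi algebraic closure}, Ann. of Math. 55 (1952), 373--390.
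\bibitem{Schn} P.~Schneider, \emph{Nonarchimedean functional analysis}, Springer, 2002.
\bibitem{Sch} P.~Scholze, \emph{Perfectoid spaces}, Publ. Math. IH\'ES 116 (2012), 245--313.
\bibitem{Ser} J.-P.~Serre, \emph{Galois cohomology}, Springer, 1997.
\bibitem{Tem} M.~Temkin, \emph{Desingularization of quasi-excellent schemes in characteristic zero}, Adv. Math. 219 (2008), 488--522.
\end{thebibliography}

\end{document}
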